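\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{paralist,url,anysize}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem{thmnonumber}{\bf Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak{S}_3}

\begin{document}

\title{Linear subdivisions of the 4-simplex need not be collapsible}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a 1967 theorem of Chillingworth, every linear triangulation of a convex $3$-polytope is collapsible. We show that this is already false in dimension four, by constructing a non-collapsible linear subdivision of the $4$-simplex. This answers questions of Lickorish and Hudson in the lowest possible dimension. For every $d \ge 4$, we also obtain arbitrarily large linear subdivisions of the $d$-simplex on which every discrete Morse function leaves a fixed fraction of the faces critical.
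\end{abstract}

\section{Introduction}

How much combinatorial structure does a triangulation inherit from the shape of the set it triangulates? We study this question for one geometric hypothesis, convexity, and two combinatorial conclusions, collapsibility and perfection.

\textsc{Convexity} of a simplicial complex means that it can be realized with straight simplices in a Euclidean space so that their union is convex. The basic examples are the \emph{linear subdivisions} of a simplex.

\textsc{Collapsibility} goes back to Whitehead~\cite{Whitehead}. A face is \emph{free} if exactly one other face contains it, and an \emph{elementary collapse} removes these two faces. A complex is collapsible if elementary collapses can reduce it to a vertex. Unlike contractibility, this depends on the triangulation: there are non-collapsible triangulations of the $d$-ball for each $d \ge 3$~\cite{BING,GOO}.

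\textsc{Perfection} comes from Forman's discrete Morse theory~\cite{Forman}. A \emph{discrete Morse function} amounts to a way of taking a complex apart in which, besides performing elementary collapses, one may remove maximal faces. The faces removed in this second way are called \emph{critical}. The number of critical $i$-faces is at least the $i$-th Betti number, and the complex is \emph{perfect} if equality can be attained for all $i$ at once. A ball is perfect exactly when it is collapsible.

\medskip
In low dimensions, convexity implies both properties.

\begin{theorem}[Chillingworth~\cite{CHIL}] \label{thm:Chil}
Linear triangulations of convex polytopes of dimension at most $3$ are collapsible.
\end{theorem}

What happens from dimension four on is a classical problem of PL topology. Lickorish conjectured that all linear subdivisions of the $d$-simplex are collapsible, and Goodrick conjectured the same for all star-shaped complexes~\cite[Problem~5.5]{Kirby}. Hudson asked whether a collapse of a complex onto a subcomplex can always be carried out in any linear subdivision~\cite[p.~44]{Hudson}. An affirmative answer to either of the last two problems would imply Lickorish's conjecture.

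The closest earlier results, all due to Adiprasito and Benedetti, point in the positive direction. They proved that convex $3$-complexes are even non-evasive, and that tight complexes in $\R^3$ are perfect~\cite{ABtight}; that paper singles out convex $4$-complexes as the first open case. They later showed that in every dimension a convex complex becomes collapsible after one barycentric subdivision~\cite{ABconvex}, and shellable after two~\cite{ABshell}.

We prove that the conjecture fails at the first opportunity.

\begin{thmnonumber}[Theorem~\ref{thm:four}] \label{main:four}
There is a linear subdivision of the $4$-simplex that is not collapsible. It does not even collapse onto a $2$-dimensional complex.
\end{thmnonumber}

Thus Theorem~\ref{thm:Chil} is sharp, and the barycentric subdivision in~\cite{ABconvex} cannot be dispensed with. The example persists in all higher dimensions, and it can be made arbitrarily far from perfect.

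\begin{thmnonumber}[Theorem~\ref{thm:all} \& Corollary~\ref{cor:linear}] \label{main:all}
For all $d \ge 4$ and $m \ge 1$, there is a linear subdivision of the $d$-simplex on which every discrete Morse function has at least $m$ critical $(d-1)$-faces. Moreover, the number of facets can be taken to be at most $C_d \, m$, with $C_d$ depending only on~$d$.
\end{thmnonumber}

The linear bound is optimal up to the constant, since a ball with $f$ facets has at most $(d+1)f$ faces of dimension $d-1$. Our subdivisions leave the boundary of the simplex untouched, so they can be inserted anywhere.

\begin{thmnonumber}[Corollary~\ref{cor:every}] \label{main:every}
Every simplicial complex of dimension at least $4$ has a linear subdivision that is neither collapsible nor perfect.
\end{thmnonumber}

In dimension at most three, Hudson's question has an affirmative answer by Chillingworth's work~\cite{CHIL}; see also~\cite[Chapter~2]{Athesis}. So a collapsible complex stays collapsible under all linear subdivisions \emph{if and only if} its dimension is at most three.

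Our starting point is the knot-theoretic obstruction developed by Goodrick~\cite{GOO}, Lickorish--Martin~\cite{LICKMAR}, Lickorish~\cite{LICK}, Benedetti--Ziegler~\cite{BZ} and Benedetti~\cite{Benedetti}. If $L$ is a codimension-two subcomplex in the interior of a collapsible ball, then the fundamental group of the complement of $L$ has a generating set with at most one element for each facet of $L$. This is hard to use against convex balls, because a few straight simplices cannot be very knotted.

We get around this by improving the count. A whole \emph{bundle} of triangles of $L$ costs only one generator, provided that any two of them lie in a common $4$-simplex and have the same meridian there ({\bf Lemma~\ref{lem:count}}). For $L$ we take $n$ copies of an explicit complex with $32$ triangles, the \emph{pinwheel}. The complement of $L$ has $3^n$ Fox colorings that are constant near the vertices shared by the copies ({\bf Proposition~\ref{prop:colorings}}). The main geometric step is to position the copies in $\R^4$ so that their $32n$ triangles fall into bundles of any prescribed size $N$ ({\bf Proposition~\ref{prop:stages}}). For large $N$, the resulting $32n/N$ generators are too few to account for all the colorings.

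\section{An obstruction to collapsibility} \label{sec:obstruction}

All complexes are finite, and $\sigma \ast \tau$ denotes the simplex spanned by $\sigma$ and $\tau$. We think of a discrete Morse function as a sequence of removals that exhausts the nonempty faces, as in the Introduction; see~\cite{Forman,Chari}. The two faces removed in an elementary collapse are said to be \emph{matched}. Such a sequence restricts to any subcomplex $D$. A face of $D$ is critical for the restriction if and only if it was critical, or was matched with a face outside $D$.

Let $B$ be a linear triangulation of a $d$-simplex. We call its $(d-1)$-faces \emph{walls} and its $(d-2)$-faces \emph{hinges}. The \emph{dual graph} $G(B)$ has one node for each facet, and one more node $\infty$ for the exterior of $B$. Each wall gives an edge, which joins the nodes on its two sides. The walls containing a given hinge $\rho$ form a cycle in $G(B)$. A \emph{meridian} of $\rho$ is a loop that follows some path from $\infty$ to a node of this cycle, goes once around the cycle, and returns along the same path.

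\begin{definition} \label{def:marking}
A \emph{marking} of $B$ consists of a set of \emph{marked} hinges, a partition of this set into \emph{bundles}, and, for any two hinges in the same bundle, a chosen facet that contains both. This facet is called their \emph{bridge}.

A \emph{coloring} of a marked ball is a homomorphism from $\pi_1(G(B),\infty)$ to the symmetric group $\Sym$ with the following two properties.
\begin{compactenum}[(C1)]
\item The meridians of unmarked hinges are sent to the identity.
\item If $\rho \ne \rho'$ are in the same bundle, then their meridians along a common path from $\infty$ to their bridge are sent to the same transposition.
\end{compactenum}
\end{definition}

Condition (C2) depends neither on the path, nor on the directions in which the two cycles are traversed.

\begin{lemma} \label{lem:count}
Suppose that $B$ has a marking with $b$ bundles, and a discrete Morse function with $c$ critical walls. Then $B$ has at most $6^{\,b+c}$ colorings.
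\end{lemma}

\begin{proof}
If a wall is matched with a facet $\sigma$, direct the corresponding edge of $G(B)$ away from $\sigma$. It then points to $\infty$ or to a facet removed before $\sigma$, and each node has at most one outgoing edge. So these edges form a forest, which we extend to a spanning tree. Homomorphisms $\pi_1(G(B),\infty) \to \Sym$ correspond to labelings of the oriented edges by elements of $\Sym$, in which opposite orientations get inverse labels and tree edges get the identity.

In each bundle, consider the hinges that are matched with a wall. If there are any, call the one that is removed first the \emph{leader} of the bundle. We claim that a coloring is determined by its labels on the critical walls and on the walls matched with leaders. There are at most $b+c$ such walls, so the claim implies the lemma.

We recover the labels of the other walls in the order of removal. A wall matched with a facet is labeled by the identity. Now let $\tau$ be a wall matched with a hinge $\rho$ that is not a leader. When $\tau$ is removed, $\rho$ is free, so the labels of all other walls containing $\rho$ are already known. It therefore suffices to know the product of the labels around the cycle of $\rho$, starting at some node. If $\rho$ is unmarked, this product is the identity by (C1). If $\rho$ is marked, let $\rho'$ be the leader of its bundle. Every wall containing $\rho'$ was removed before $\tau$, so we know the product around $\rho'$ starting at the bridge of $\rho$ and $\rho'$. By (C2), it equals the product around $\rho$ starting at the same node.
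\end{proof}

\begin{rem}
When all bundles are singletons, this is a version of the obstruction cited in the Introduction. Large bundles are where dimension four makes a difference. In a $3$-ball, the edges at a vertex $y$ are the vertices of a planar graph, the $1$-skeleton of the link of $y$; so at most four of them can pairwise lie in common tetrahedra. In a $4$-ball the link is $3$-dimensional, and it has room for arbitrarily large complete graphs.
\end{rem}

\section{Pinwheels and their colorings} \label{sec:pinwheel}

It is convenient to let some vertices lie at infinity. We regard $S^d$ as the set of rays from the origin of $\R^{d+1}$. A \emph{spherical simplex} is the set of rays in a cone spanned by linearly independent vectors. A \emph{spherical complex} is a collection of spherical simplices, closed under taking faces, any two of which meet in a common (possibly empty) face. In other words, it is a simplicial fan. We identify $\R^d$ with the open hemisphere where the last coordinate is positive, so that the spherical complexes in this hemisphere are the linear complexes in $\R^d$.

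\begin{theorem}[Rohrer~\cite{Rohrer}; cf.\ Ewald--Ishida~\cite{EI}] \label{thm:completion}
Every spherical complex in $S^d$ is a subcomplex of a spherical complex that covers $S^d$.
\end{theorem}

We will check that simplices intersect properly by passing to limits, in which several vertices may merge.

\begin{lemma} \label{lem:limit}
Let $\sigma_\mu$ and $\tau_\mu$ be spherical simplices whose vertices converge as $\mu \to \infty$. Suppose that the limits span simplices $\sigma$ and $\tau$ that meet in a common face $\rho$. Suppose also that the vertices shared by $\sigma_\mu$ and $\tau_\mu$ converge bijectively to the vertices of $\rho$, and that no other vertex converges to a vertex of $\rho$. Then for large $\mu$, the intersection $\sigma_\mu \cap \tau_\mu$ is the face spanned by the shared vertices.
\end{lemma}

\begin{proof}
Some linear functional vanishes on $\rho$, is positive on the other vertices of $\sigma$, and is negative on the other vertices of $\tau$. The vertices of $\rho$ are linearly independent. So for large $\mu$, a small correction of this functional vanishes on the shared vertices of $\sigma_\mu$ and $\tau_\mu$, and it keeps its signs on the remaining ones.
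\end{proof}

\begin{Cor} \label{cor:tools}
\begin{compactenum}[\rm (1)]
\item A sufficiently small displacement of the vertices turns a spherical complex into an isomorphic spherical complex. The isomorphism extends to a PL homeomorphism of $S^d$.
\item If $X$ is a linear complex in the interior of a $d$-simplex $\Delta$, then some linear triangulation of $\Delta$ contains $X \cup \partial \Delta$ as a subcomplex.
\end{compactenum}
\end{Cor}

\begin{proof}
For (1), complete the complex by Theorem~\ref{thm:completion}. By Lemma~\ref{lem:limit}, the completion remains a complex after a small displacement. The induced simplicial map is a continuous injection of $S^d$ into itself, hence a homeomorphism. For (2), complete $X \cup \partial\Delta$ and keep the simplices that lie in $\Delta$.
\end{proof}

From now on $d=4$. We write the vectors of $\R^5$ as $(x,t,h)$ with $x \in \R^3$, and we call $t$ the \emph{time}. The point $(x,t) \in \R^4$ is the ray through $(x,t,1)$. The $2$-sphere $\{t=h=0\}$ is the \emph{horizon}; for $0 \ne u \in \R^3$, we write $[u]$ for the ray through $(u,0,0)$. Points of $\R^4$ are called \emph{finite}. If a simplex has finite vertices $v_1, \ldots, v_i$ and horizon vertices $[u_1], \ldots, [u_j]$, then it consists of its \emph{finite part}
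\[ \operatorname{conv}(v_1, \ldots, v_i) + \R_{\ge 0}\,(u_1,0) + \cdots + \R_{\ge 0}\,(u_j,0) \]
and of its \emph{horizon face}, spanned by $[u_1], \ldots, [u_j]$.

A \emph{Galilean map} is a map of the form
\[ g(x,t) = (x + t\xi + \xi', \ t + \theta), \qquad \xi, \xi' \in \R^3, \ \theta \in \R. \]
These maps form a group. They extend to linear automorphisms of $\R^5$ that fix the horizon pointwise. The \emph{slab} of $g$ is the set of finite points with $|t - \theta| \le 1$.

\medskip
The pinwheel is built from four planar regions, each of which is threaded through the next. To describe them, give $\R^3$ barycentric coordinates $\lambda_0, \ldots, \lambda_3$, with $\lambda_0 + \lambda_1 + \lambda_2 + \lambda_3 = 1$ and indices taken modulo $4$. The $i$-th \emph{dart} is
\[ D_i := \{ \ \lambda_{i+3} = 0, \quad \lambda_{i+1} - 3 \, \le \, 4\,|\lambda_{i+2}| \, \le \, \lambda_{i+1} + 1 \ \}. \]
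It is the union of the two half-strips $[v_i, v_i'] + \R_{\ge 0}\, u_i^{\pm}$, where
\[ v_0 = (2,-1,0,0), \quad v_0' = (-2,3,0,0), \quad u_0^+ = (-5,4,1,0), \quad u_0^- = (-3,4,-1,0), \]
and the other points and vectors are obtained by shifting the coordinates cyclically. The boundary of $D_i$ consists of the four rays that start at $v_i$ or $v_i'$ in the directions $u_i^\pm$. No two of the eight vectors $u_i^\pm$ are parallel.

The segment $I_i := D_i \cap \{\lambda_i = 0\}$ cuts $D_i$ into the \emph{head} $D_i \cap \{\lambda_i \ge 0\}$, which is a bounded triangle with apex $v_i$, and the \emph{tail} $D_i \cap \{\lambda_i \le 0\}$.

\begin{lemma} \label{lem:darts}
The darts $D_i$ and $D_{i+2}$ are disjoint. The darts $D_i$ and $D_{i+1}$ meet transversally along $I_i$, which lies in the relative interior of the head of $D_{i+1}$.
\end{lemma}

\begin{proof}
By symmetry, let $i=0$. A point of $D_0 \cap D_2$ would have $\lambda_1 = \lambda_3 = 0$ and $|\lambda_0|, |\lambda_2| \le \frac14$, so its coordinates could not add up to $1$. Since $D_1$ lies in the plane $\lambda_0 = 0$, the intersection $D_0 \cap D_1$ is contained in
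\[ I_0 = \{ (0, 1-s, s, 0) \ : \ -\tfrac23 \le s \le \tfrac25 \}. \]
On this segment we have $\lambda_2 - 3 < 4|\lambda_3| < \lambda_2 + 1$ and $\lambda_1 > 0$, as required.
\end{proof}

Place the darts at time $0$. By Lemma~\ref{lem:darts} their boundaries are pairwise disjoint. Together with the set $Y$ of the eight horizon points $[u_i^\pm]$, the boundaries form a spherical complex $\Gamma$ consisting of four disjoint $4$-cycles. Let $p = (0,-1)$ and $q=(0,1)$ in $\R^3 \times \R$. The \emph{pinwheel} is the suspension
\[ P := (p \ast \Gamma) \cup (q \ast \Gamma). \]
It has $32$ triangles. We list them as $y_k \ast e_k$ for $1 \le k \le 32$, where $y_k \in Y$ and $e_k$ is a finite edge. The two endpoints of $e_k$ have different times. The finite part of $g(P)$ lies in the slab of $g$.

The next proposition produces Fox colorings~\cite{Fox} of a union of pinwheels. The heads of the darts carry the colors, and passing through the next dart resets the color of each tail to zero.

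\begin{proposition} \label{prop:colorings}
Let $g_1, \ldots, g_n$ be Galilean maps with pairwise disjoint slabs, and let $L = g_1(P) \cup \cdots \cup g_n(P)$. There are at least $3^n$ homomorphisms $\pi_1(S^4 \setminus L) \to \Sym$ such that
\begin{compactenum}[\rm (i)]
\item the meridians of all triangles of $L$ are sent to transpositions, and
\item each $y \in Y$ has a connected open neighborhood $U$ for which the image of $\pi_1(U \setminus L)$ has order at most two.
\end{compactenum}
\end{proposition}

\begin{proof}
Take the base point in the hemisphere $h<0$. Let $W_i$ be the suspension of the closure of $D_i$, with apices $p$ and $q$. The homeomorphism $(x,t) \mapsto (x/(1-|t|), \, t)$ of the open slab $|t|<1$ takes $P$ to $\Gamma \times (-1,1)$ and $W_i$ to $D_i \times (-1,1)$. The points of $W_i$ outside this open slab all belong to $P$.

Let $W$ be the union of all the sets $g_j(W_i)$. By Lemma~\ref{lem:darts} and the disjointness of the slabs, $W \setminus L$ is a closed subset of $S^4 \setminus L$, and it is a PL hypersurface without boundary except for transversal double crossings. These occur along the suspensions of the segments $I_i$.

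View $\Sym$ as the permutation group of $\F_3$. Its transpositions are the reflections $r_a(z) = 2a - z$, for $a \in \F_3$, and they satisfy $r_a r_{a'} r_a = r_{2a-a'}$. Fix $(a_1, \ldots, a_n) \in \F_3^{\,n}$. In $g_j(W_i)$, label the suspended head by $r_{(-1)^i a_j}$ and the suspended tail by $r_0$. To a loop in general position, assign the product of the labels that it crosses, in order. A homotopy in general position meets the double locus in finitely many points. Around such a point one reads, with $a = (-1)^i a_j$,
\[ r_a \, r_{-a} \, r_0 \, r_{-a} = r_a \, r_{-2a} = r_a \, r_a = 1. \]
So the product depends only on the homotopy class of the loop, and we have defined a homomorphism.

A small circle around a generic point of a triangle of $L$ crosses $W$ exactly once, which gives (i). The suspended heads are compact subsets of $\R^4$. Hence a small neighborhood of $y \in Y$ meets only sheets labeled $r_0$, which gives (ii).

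It remains to see that the $3^n$ homomorphisms are distinct. Fix $j$, and change coordinates so that $g_j$ is the identity. At time $0$, take a small circle around the ray $v_0 + \R_{\ge 0}\, u_0^+$ at the point $(1.5, \, -0.6, \, 0.1, \, 0)$. It crosses $W$ only once, in the head of $D_0$. It also enters the region
\[ \lambda_0>0, \quad \lambda_1<0, \quad \lambda_2>0, \quad \lambda_3>0, \]
which misses all the darts. From there, travel in the direction $(1,-3,1,1)$ to a horizon point, which is not in $Y$, and then through $h<0$ to the base point. This path avoids $W$. We obtain a loop, independent of $(a_1, \ldots, a_n)$, that is sent to $r_{a_j}$.
\end{proof}

\section{Main Results} \label{sec:main}

In this section we join the triangles of many pinwheels by bridges ({\bf Proposition~\ref{prop:stages}}), and we deduce that some convex $4$-ball is not collapsible ({\bf Theorem~\ref{thm:four}}). We will treat the $32$ triangles of $P$ one at a time. To begin, we attach to each of them a thin tetrahedron, which reserves the room that its bridges will later occupy.

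\begin{lemma} \label{lem:wedges}
There are distinct horizon points $z_1, \ldots, z_{32}$, none of them in $Y$, such that the tetrahedra $y_k \ast e_k \ast z_k$ and their faces form a spherical complex.
\end{lemma}

\begin{proof}
Let $u$ be one of the vectors $u_i^\pm$. As $u$ is not parallel to $v_i - v_i'$, there is a linear functional $\psi$ on $\R^3$ with $\psi(u)=0$ and $\psi(v_i) > \psi(v_i')$. For each $v \in \{v_i, v_i'\}$ choose two vectors $w_1, w_2$ such that $u, w_1, w_2$ is a basis of $\R^3$. We require $\psi(w_1)$ and $\psi(w_2)$ to be positive if $v = v_i$, and negative if $v = v_i'$. For $\delta>0$, attach to the edge $v \ast [u]$ of $\Gamma$ the two triangles
\[ v \ast [u] \ast [u + \delta w_1] \qquad \text{and} \qquad v \ast [u] \ast [u + \delta w_2]. \]

For small $\delta$, any two of these $32$ triangles intersect properly. If they have different $u$, this follows from Lemma~\ref{lem:limit}, since they converge to edges of $\Gamma$ as $\delta \to 0$. If they have the same $u$ but different $v$, the functional $\psi(x) - \frac12 (\psi(v_i) + \psi(v_i'))\, h$ shows that they meet only in $[u]$. If they have the same $u$ and the same $v$, they are faces of a common tetrahedron.

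So the triangles form a spherical complex in $\{t=0\}$. Since $p$ and $q$ lie on opposite sides of this hyperplane, the suspension with apices $p$ and $q$ is a spherical complex too. In it, keep the cones from $p$ over the triangles involving a $w_1$, and the cones from $q$ over those involving a $w_2$.
\end{proof}

Fix these points $z_k$, and fix an integer $N \ge 2$.

\begin{definition} \label{def:stage}
Let $0 \le \ell \le 32$. A \emph{complex of stage $\ell$} is a spherical complex that, for some Galilean maps $g_1, \ldots, g_n$ with pairwise disjoint slabs, consists of the following simplices and their faces:
\begin{compactenum}[(a)]
\item for each $k > \ell$, the $n$ tetrahedra $y_k \ast g_\nu(e_k) \ast z_k$;
\item for each $k \le \ell$, the $4$-simplices $y_k \ast g_\nu(e_k) \ast g_{\nu'}(e_k)$, where $\nu \ne \nu'$ lie in the same class of a partition of $\{1, \ldots, n\}$ into classes of size $N$. The partition may depend on $k$.
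\end{compactenum}
\end{definition}

Such a complex contains the pinwheels $g_1(P), \ldots, g_n(P)$. Lemma~\ref{lem:wedges} provides a complex of stage $0$, with $n=1$.

To pass to the next stage, we place many copies of the complex along a moment curve, each moving with the velocity of the curve. Seen from any one copy, all the others, the earlier as well as the later ones, then lie far away in almost the same direction. We let this be a direction reserved by Lemma~\ref{lem:wedges}.

\begin{proposition} \label{prop:stages}
For every $N \ge 2$, there is a complex of stage $32$.
\end{proposition}

\begin{proof}
Let $X$ be a complex of stage $\ell-1$, with maps $g_1, \ldots, g_n$. We construct one of stage $\ell$. Put $y := y_\ell = [u]$ and $z := z_\ell = [w]$, and complete $u, w$ to a basis $u, w, w'$ of $\R^3$. Write $e^\nu := g_\nu(e_\ell)$, and let $X'$ be the subcomplex of the faces of $X$ that do not contain $z$. Thus $X$ is the union of $X'$ and of the tetrahedra $y \ast e^\nu \ast z$.

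Let $M := N^n$, and identify the integers $1, \ldots, M$ with the words of length $n$ in $N$ letters. Call $i$ and $j$ \emph{$\nu$-neighbors} if their words differ in position $\nu$ and nowhere else. For $\eta>0$, set
\[ z(s) := [\, w + \eta s w' \,], \qquad \gamma(s) := s^2 w + \eta s^3 w'. \]
By Corollary~\ref{cor:tools}(1), we can fix $\eta$ so small that for all $0 \le s \le 3M$, moving the vertex $z$ to $z(s)$ turns $X$ into a spherical complex $X(s)$. For $s \ne s'$, the points $y, z(s), z(s')$ are linearly independent.

For a large parameter $\mu$ and for $1 \le j \le M$, define the Galilean map
\[ G_j(x,t) := \big( x + \mu t \, \gamma'(j) + \mu^2 \gamma(j), \ \ t + \mu j \big). \]
Our new complex consists of the copies $G_1(X'), \ldots, G_M(X')$ and of the \emph{new bridges}
\[ y \ast G_i(e^\nu) \ast G_j(e^\nu), \qquad 1 \le \nu \le n, \quad i \text{ and } j \text{ $\nu$-neighbors}, \]
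together with their faces. For large $\mu$, the $nM$ maps $G_j g_\nu$ have disjoint slabs. For each $\nu$, the relation of being equal or $\nu$-neighbors splits $\{1, \ldots, M\}$ into classes of size $N$. Since the maps $G_j$ fix the horizon, we get exactly the simplices that Definition~\ref{def:stage} prescribes for stage $\ell$. We must show that for large $\mu$, the new bridges are non-degenerate and all the simplices intersect properly.

A direct computation gives, for $i \ne j$,
\begin{equation} \label{eq:relative}
G_j^{-1} G_i (x,t) = \big( x + \mu t \, \alpha + \mu^2 \beta, \ \ t + \mu (i-j) \big),
\end{equation}
where
\begin{align*}
\alpha &= \gamma'(i) - \gamma'(j) = 2(i-j) \big( w + \tfrac32 \eta (i+j) \, w' \big), \\
\beta &= \gamma(i) - \gamma(j) - (i-j)\gamma'(j) = (i-j)^2 \big( w + \eta (i+2j) \, w' \big).
\end{align*}
As $\frac32(i+j) \ne i + 2j$, the vectors $u, \alpha, \beta$ are a basis of $\R^3$.

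\smallskip
\emph{Non-degeneracy.} Apply $G_j^{-1}$ to a new bridge. Let $A_1, A_2 \in \R^5$ be the endpoints of $e^\nu$, with $h=1$ and times $t_1 \ne t_2$, and let $A_1', A_2'$ be their images under $G_j^{-1}G_i$. The linear span of the five vertices contains $A_1$, $A_2$ and $(u,0,0)$. It also contains
\[ (A_1' - A_1) - (A_2' - A_2) = \mu (t_1 - t_2) \, (\alpha, 0, 0), \]
and the vector $\mu^{-2} (A_1' - A_1)$, which tends to $(\beta,0,0)$. Since $A_1$, $A_2$, $(u,0,0)$, $(\alpha,0,0)$, $(\beta,0,0)$ form a basis of $\R^5$, the bridge is a $4$-simplex for large $\mu$.

\smallskip
Say that a simplex of $G_j(X')$ has \emph{support} $\{j\}$, and that the new bridge above has support $\{i,j\}$. (A simplex in the horizon belongs to all copies; assign it to any one of them.) Different new bridges have different supports. We now consider two simplices, and distinguish two cases.

\smallskip
\emph{Case 1: The supports share an index $j$.} If both simplices are in $G_j(X')$, there is nothing to prove. Otherwise, apply $G_j^{-1}$ and let $\mu \to \infty$. The simplices of the $j$-th copy become those of $X'$, and do not move. By~\eqref{eq:relative}, all finite vertices of the $i$-th copy converge to $z(i+2j)$. So a new bridge with support $\{i,j\}$ converges to the tetrahedron $y \ast e^\nu \ast z(i+2j)$. This tetrahedron meets any simplex of $X'$ in a common face, because both belong to $X(i+2j)$.

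Two different new bridges converge to tetrahedra $y \ast e^\nu \ast z(s)$ and $y \ast e^{\nu'} \ast z(s')$ with $s \ne s'$. If $\nu = \nu'$, their five vertices are linearly independent, so they meet in the face $y \ast e^\nu$. If $\nu \ne \nu'$, their finite parts lie in disjoint slabs, and their horizon faces meet only in $y$.

In each of these situations, the two merging vertices of a bridge converge to a vertex outside the common face. So Lemma~\ref{lem:limit} applies.

\smallskip
\emph{Case 2: The supports are disjoint.} Apply the map $(x,t,h) \mapsto (\mu^{-2} x, \, \mu^{-1} t, \, h)$, which fixes the points of the horizon, and let $\mu \to \infty$. All finite vertices of the $j$-th copy converge to the point
\[ o_j := (\gamma(j), \, j) \in \R^4. \]
A simplex of the $j$-th copy with horizon face $\sigma$ converges to $o_j \ast \sigma$, or to $\sigma$ if it has no finite vertex. A new bridge converges to a triangle $y \ast o_i \ast o_j$. The horizon faces of all these limits belong to $X'$, so they intersect properly. The only vertices shared by our two simplices are their common horizon vertices. By Lemma~\ref{lem:limit}, it is therefore enough to show that the finite parts of the two limits are disjoint.
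\begin{compactitem}[ --- ]
\item The finite parts of $o_i \ast \sigma$ and $o_j \ast \tau$ lie at the different times $i$ and $j$.
\item Consider two triangles $y \ast o_i \ast o_j$ and $y \ast o_{i'} \ast o_{j'}$, and project $\R^4$ along $(u,0)$. In the coordinates given by $w$, $w'$ and time, $o_j$ projects to $(j^2, \eta j^3, j)$. Four distinct points of this curve are affinely independent, so the finite parts of the triangles project to disjoint segments.
\item Consider $y \ast o_i \ast o_j$ and $o_k \ast \sigma$, with $i<j$ and $k \notin \{i,j\}$. Their finite parts can only meet at time $k$, so we may assume $i<k<j$. The slice of the triangle at that time is the ray
\[ \gamma(k) \, + \, (k-i)(j-k) \big( w + \eta s w' \big) \, + \, \R_{\ge 0}\, u, \qquad s = i+j+k. \]
If this ray met $o_k \ast \sigma$, then $\sigma$ would contain a point of the edge $y \ast z(s)$ other than $y$. This is impossible, because in the complex $X(s)$ this edge meets $X'$ only in $y$.
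\end{compactitem}

\smallskip
There are finitely many pairs of simplices, so one sufficiently large $\mu$ works for all of them. This completes the inductive step.
\end{proof}

We can now put the colorings and the bridges together.

\begin{proposition} \label{prop:marked}
For every $N \ge 2$, there are an integer $n \ge N$ and a linear subdivision $B$ of the $4$-simplex, with unsubdivided boundary, that has a marking with $32n/N$ bundles and at least $3^n$ colorings.
\end{proposition}

\begin{proof}
Let $X$ be a complex of stage $32$, and let $L \subset X$ be the union of its $n$ pinwheels. The only vertices of $X$ that are not finite are the eight points of $Y$. Push them slightly into the hemisphere $h>0$. By Corollary~\ref{cor:tools}(1), this turns $X$ into a linear complex in $\R^4$, and the change is realized by a PL homeomorphism of $S^4$. So the conclusion of Proposition~\ref{prop:colorings} still holds for the displaced $L$ and $Y$, for which we keep the same names.

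Choose a $4$-simplex $\Delta$ that contains $X$ in its interior. By Corollary~\ref{cor:tools}(2), some linear triangulation $B$ of $\Delta$ contains $X \cup \partial \Delta$. Mark the $32n$ triangles of $L$. The partitions in Definition~\ref{def:stage}(b) divide them into bundles of size $N$, and the $4$-simplices listed there are facets of $B$, which we take as bridges.

Together with the exterior of $\Delta$, the faces of $B$ form a cell decomposition of $S^4$. Embed $G(B)$ as the $1$-skeleton of the dual decomposition, and move the base point to $\infty$ along any path. By general position, the map $\pi_1(G(B),\infty) \to \pi_1(S^4 \setminus L, \infty)$ is onto. So Proposition~\ref{prop:colorings} yields $3^n$ distinct homomorphisms $\pi_1(G(B),\infty) \to \Sym$. We check that they are colorings.

The cycle of an unmarked hinge bounds a dual $2$-cell, which misses $L$. This proves (C1). Now let $\rho$ and $\rho'$ be two triangles in the same bundle. They share a vertex $y \in Y$. All facets and walls that contain $\rho$ or $\rho'$ contain $y$, so the two cycles lie in the open star of $y$. We regard them as loops based at the barycenter of the bridge. Since $L$ is a subcomplex of $B$, both loops can be shrunk radially towards $y$, without meeting $L$, until they lie in the neighborhood $U$ of Proposition~\ref{prop:colorings}(ii). Hence the two meridians are sent into a common subgroup of order at most two. By Proposition~\ref{prop:colorings}(i) both images are transpositions, so they are equal. This proves (C2).
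\end{proof}

\begin{theorem} \label{thm:four}
Some linear subdivision of the $4$-simplex does not collapse onto any complex of dimension at most $2$. In particular, it is not collapsible.
\end{theorem}

\begin{proof}
Take the ball $B$ of Proposition~\ref{prop:marked} with $N=128$, so that there are $n/4$ bundles. Suppose that $B$ collapses onto a complex of dimension at most $2$. Declaring the remaining faces critical, we get a discrete Morse function with no critical walls. Then Lemma~\ref{lem:count} gives $3^n \le 6^{\,n/4}$, which is false.
\end{proof}

\begin{rem}
Convex balls are tight and star-shaped, and non-evasive complexes are collapsible. So this one ball also contradicts Goodrick's conjecture, and it shows that neither the non-evasiveness of convex $3$-complexes nor the perfection of tight $3$-manifolds~\cite{ABtight} extends to dimension four.
\end{rem}

\section{Higher dimensions and open problems} \label{sec:higher}

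Cones are always collapsible, so we raise the dimension by suspending. This only doubles the number of bundles, a loss that we can offset by increasing $N$.

\begin{lemma} \label{lem:suspension}
Let $B$ be a marked linear subdivision of the $d$-simplex, with $b$ bundles. The suspension $\Sigma B$ is a linear subdivision of the $(d+1)$-simplex. It has a marking with $2b$ bundles and at least as many colorings as $B$.
\end{lemma}

\begin{proof}
Place the simplex subdivided by $B$ in a hyperplane of $\R^{d+1}$. Choose apices $a$ and $a'$ on opposite sides of the hyperplane, so that their midpoint is a vertex of the simplex. Then $(a \ast B) \cup (a' \ast B)$ triangulates a $(d+1)$-simplex.

Each bundle of $B$ gives two bundles of $\Sigma B$, by coning its hinges and bridges with $a$ or with $a'$. Define a map $G(\Sigma B) \to G(B)$ as follows. Fix the node $\infty$. For each facet or wall $\sigma$ of $B$, send $a \ast \sigma$ and $a' \ast \sigma$ to $\sigma$. Contract the remaining edges of $G(\Sigma B)$, which correspond to the facets of $B$. This map has a section, so it is onto on fundamental groups.

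For a hinge $\rho$ of $B$, the cycles of $a \ast \rho$ and $a' \ast \rho$ are mapped isomorphically onto the cycle of $\rho$. Any other hinge of $\Sigma B$ is a wall $\tau$ of $B$, and its cycle is mapped to a path that crosses the edge $\tau$ and comes back. So distinct colorings of $B$ pull back to distinct colorings of $\Sigma B$.
\end{proof}

\begin{theorem} \label{thm:all}
For all $d \ge 4$ and $m \ge 1$, there is a linear subdivision $K(d,m)$ of the $d$-simplex, with unsubdivided boundary, on which every discrete Morse function has at least $m$ critical interior $(d-1)$-faces.
\end{theorem}

\begin{proof}
Choose $N \ge 2^{d+3}$ with $N/4 \ge m + 5 \cdot 2^{d-4}$. Let $B'$ be the $(d-4)$-fold suspension of the ball of Proposition~\ref{prop:marked}. By Lemma~\ref{lem:suspension}, it is a linear subdivision of the $d$-simplex with at least $3^n$ colorings and
\[ b \, = \, 2^{d-4} \cdot 32 \, n/N \, \le \, n/4 \]
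bundles. If a discrete Morse function on $B'$ has $c$ critical walls, then $3^n \le 6^{\,b+c} \le 9^{\,b+c}$ by Lemma~\ref{lem:count}. Hence $c \ge n/4 \ge N/4$. Only $5 \cdot 2^{d-4}$ walls lie on the boundary of $B'$, so at least $m$ of the critical walls are interior.

Now place $B'$ in the interior of a larger $d$-simplex, and extend it by Corollary~\ref{cor:tools}(2) to a triangulation $K(d,m)$ with unsubdivided boundary. Given a discrete Morse function on $K(d,m)$, restrict it to $B'$. An interior wall of $B'$ cannot be matched with a face outside $B'$. So the $m$ interior walls that are critical for the restriction are critical in $K(d,m)$ as well.
\end{proof}

\begin{Cor} \label{cor:every}
Let $C$ be a simplicial complex of dimension $d \ge 4$, with $f$ faces of dimension $d$. Replace each of them by a copy of $K(d,m)$. Then every discrete Morse function on the resulting linear subdivision has at least $mf$ critical $(d-1)$-faces. For large $m$, this subdivision is neither collapsible nor perfect over any field.
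\end{Cor}

\begin{proof}
The replacement is possible because the boundary of $K(d,m)$ is unsubdivided. Restricting a discrete Morse function to each copy, as in the previous proof, we find $m$ critical $(d-1)$-faces in the interior of each. For the last claim, let $m$ exceed the number of $(d-1)$-faces of $C$, which bounds its $(d-1)$-st Betti number over any field.
\end{proof}

In particular, every convex polytope of dimension at least $4$ has a non-collapsible linear triangulation.

\begin{Cor} \label{cor:linear}
For each $d \ge 4$ there is a constant $C_d$ with the following property. For every $m \ge 1$, some linear subdivision of the $d$-simplex has $C_d \, m$ facets, and all its discrete Morse functions have at least $m$ critical $(d-1)$-faces.
\end{Cor}

\begin{proof}
Let $C_d$ be the number of facets of $K(d,1)$. Cut the $d$-simplex into $m$ simplices by subdividing one edge, replace each of them by $K(d,1)$, and apply Corollary~\ref{cor:every}.
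\end{proof}

Our examples are enormous. Each of the $32$ steps in Proposition~\ref{prop:stages} replaces $n$ by $n N^n$, and we have made no attempt to economize.

\begin{question}
How few vertices can a non-collapsible convex $4$-ball have?
\end{question}

Lemma~\ref{lem:count} shows that the collapse gets stuck before the $3$-dimensional faces are exhausted. It says nothing about the later part of a collapse.

\begin{question}
If a convex $4$-ball collapses onto a $2$-dimensional complex, must it be collapsible?
\end{question}

Finally, deciding collapsibility is NP-complete for general $3$-complexes~\cite{Tancer}, while for convex $3$-complexes the answer is always yes. By Theorem~\ref{thm:four}, the problem is no longer trivial for convex $4$-complexes.

\begin{question}
Is it NP-hard to decide whether a linear subdivision of the $4$-simplex is collapsible?
\end{question}

\end{document}
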